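# Spectral self-similar measures with only sparse spectra, and the complexity of spectrality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the equally weighted self-similar measures $\mu_{b,D}$ generated by the maps $b^{-1}(x+t)$, $t\in D$, where $b$ is an integer and the digits $D\subset\mathbb Z^d$ are distinct modulo $b$. We prove two theorems in every dimension $d\ge 2^{15}$. First, for every $\varepsilon>0$ there is such a measure which is spectral and has Hausdorff dimension greater than $60$, although each of its spectra has Beurling dimension less than $\varepsilon$. Second, the set of pairs $(b,D)$ for which $\mu_{b,D}$ is spectral is $\Sigma^1_1$-complete. Hence no arithmetical condition, with any number of quantifiers, characterizes these measures. Both theorems come from digit sets which force every spectrum to carry out a prescribed counter program.

**Contents.** 1. Introduction. 2. Setup and main results. 3. Common spectra of random convolutions. 4. Rigidity of sign vectors. 5. Spectra from runs. 6. Runs from spectra. 7. Sparse spectra and complexity.

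## 1. Introduction

A compactly supported Borel probability measure $\mu$ on $\mathbb R^d$ is *spectral* if $L^2(\mu)$ has an orthonormal basis $\{e^{2\pi i\langle\lambda,x\rangle}:\lambda\in\Lambda\}$. The set $\Lambda$ is then a *spectrum*. The notion goes back to Fuglede [Fu], who conjectured that Lebesgue measure on a set is spectral exactly when the set tiles by translations. Both implications fail in general [T], [KM].

Jorgensen and Pedersen [JP] found the first singular continuous spectral measures, and it has since been a central problem to decide which self-similar and self-affine measures are spectral. A Hadamard triple is sufficient [ŁW], [DHL], and on the line so is a product-form Hadamard triple [AL2]. In the converse direction, the weights must be equal [DC]. On the line, a common contraction ratio must be the reciprocal of an integer, and the digits must be integers up to an affine map [Lu], [Li], [ALW]. This leaves the classification of integer data. It is known for special digit sets, such as consecutive digits [D], [DHLau].

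A second problem concerns the size of a spectrum. For Lebesgue measure on a bounded set, Landau's theorem [Lan] fixes its density. Dutkay, Han, Sun and Weber [DHSW] showed that, for a self-similar measure without overlap, the Beurling dimension of a spectrum is at most the Hausdorff dimension. They proved equality under a technical hypothesis and conjectured that the hypothesis is unnecessary. Dai, He and Lai [DaHL] refuted this by constructing spectra of Beurling dimension zero for Cantor measures with consecutive digits. An and Lai [AL1] extended the construction to singular measures from Hadamard triples, and intermediate dimensions also occur [LiW].

In these works sparseness is a choice, made by pushing frequencies apart. It remained possible that every spectral self-similar measure has at least one spectrum of the size that Landau's theorem suggests. Our first result is that *a self-similar measure of large dimension can be spectral while all of its spectra have Beurling dimension as small as we please* (Theorem 2.1).

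Our second result determines the exact difficulty of the classification problem. *In a fixed dimension, spectrality of self-similar measures with integer data is $\Sigma^1_1$-complete* (Theorem 2.2). This says much more than that no algorithm exists. Conditions on Hadamard triples, zeros of masks, growth rates of orthogonal sets, or divergence of explicit series are all arithmetical, and no combination of them can characterize spectrality. The quantifier over infinite sets in the definition cannot be removed.

In [DaHL] a spectrum is a labeled tree, read one digit at a time. In higher dimensions different groups of coordinates can be read at different speeds. We exploit this in two ways.

1. We construct digit sets which are not spectral, but become so when combined with a matching digit set in other coordinates. The two sets may lie at any two scales. We prove that every spectrum must make these matches, one for one.
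2. The lag between two groups of coordinates then acts as a counter. Orthogonality tests its sign, and completeness requires that no scale stays unmatched forever.

Several earlier ideas enter the proof. The matching uses Somlai's observation [So] that the product of a tiling pair has the diagonal as a spectrum. Families of subgroups without a common spectrum, and their assembly as the fibres of a single set, come from Kolountzakis and Matolcsi [KM]. Greenfeld and Tao [GT] combine tiling equations in a similar way. Our slicing lemma is of the kind used for cube tilings and product spectra [GL], [KLLL]. The configuration of sign vectors is the one in [BCT], and Proposition 4.2 is a rigidity statement of the type studied for Kochen–Specker sets [SXC]. The completeness argument in Section 5 adapts the slow growth criterion of [DaHL].

Section 2 states the results. Section 3 reduces them to common spectra of random convolutions, and Section 4 contains the finite geometry. Sections 5 and 6 prove the two directions of the correspondence between spectra and runs of a program. The main theorems are deduced in Section 7.

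## 2. Setup and main results

For a finite set $T$, let $\delta_T$ be the uniform probability measure on $T$, and let
$$m_T(\xi)=\frac1{\#T}\sum_{t\in T}e^{2\pi i\langle t,\xi\rangle}$$
be its *mask*. For an integer $b\ge2$ and a finite set $D\subset\mathbb Z^d$, put
$$\mu_{b,D}=\delta_{b^{-1}D}*\delta_{b^{-2}D}*\cdots .$$
We call $D$ *simple* if its elements are distinct modulo $b\mathbb Z^d$. We use two facts from [DHL].

- If $D$ is simple, the open set condition holds and the coding map is injective off a null set. Thus $L^2(\mu_{b,D})=L^2(D^{\mathbb N})$ and $\dim_H\mu_{b,D}=\log\#D/\log b$.
- If $\delta_{b^{-1}D}$ has a spectrum in $\mathbb Z^d$, that is, if $(b,D)$ belongs to a Hadamard triple, then $\mu_{b,D}$ is spectral.

The *Beurling dimension* of $\Lambda\subset\mathbb R^d$ is
$$\dim^+\Lambda=\limsup_{R\to\infty}\frac{\log\sup_x\#\big(\Lambda\cap(x+[0,R)^d)\big)}{\log R}.$$
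Throughout the paper $d\ge2^{15}$ is fixed.

**Theorem 2.1.** *For every $\varepsilon>0$ there are an integer $b$ and a simple set $D\subset\mathbb Z^d$ such that $\mu_{b,D}$ is spectral, $\dim_H\mu_{b,D}>60$, and $\dim^+\Lambda<\varepsilon$ for every spectrum $\Lambda$ of $\mu_{b,D}$.*

A set of finite objects is *arithmetical* if it is definable in first order arithmetic. It is $\Sigma^1_1$ if membership has the form "there is an infinite sequence of integers satisfying an arithmetical condition". It is $\Sigma^1_1$-*complete* if, in addition, every $\Sigma^1_1$ set is its preimage under a computable map.

**Theorem 2.2.** *The set of pairs $(b,D)$, with $D\subset\mathbb Z^d$ simple, for which $\mu_{b,D}$ is spectral is $\Sigma^1_1$-complete.*

**Corollary 2.3.** *No arithmetical condition on $(b,D)$ is equivalent to spectrality. Moreover, some spectral measure $\mu_{b,D}$ has no hyperarithmetical spectrum.*

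The link between the two theorems is the following notion.

**Definition 2.4.** A *program* has at most $14$ integer counters, one of them called $f$. It is a list of $p$ instructions of two kinds:

- $\operatorname{debit}(u)$: subtract $1$ from $u$;
- $\operatorname{credit}(u;v_1,v_2)$: if the *tested* counter $u$ is non-negative, one may add $1$ to one of the *targets* $v_1,v_2$.

We require that there is at least one credit instruction, that every target is also debited, and that $f$ is never tested. The list is repeated forever, and position $j$ in the resulting sequence is called *level* $j$.

A *run* executes this sequence, starting with all counters zero. It is *successful* if every debited counter is credited infinitely often. It is *full* if no permitted credit is declined. It is *slow* if, for infinitely many $t$, there is an integer $M\ge1$ such that all counters other than $f$ stay in $[-M,M]$ from level $t$ to level $t+12^{Mp}$.

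**Theorem 2.5.** *From a program one can compute $b$ and a simple set $D\subset\mathbb Z^d$ with the following properties.*

(i) *If the program has a run which is successful, full and slow, then $\mu_{b,D}$ is spectral.*

(ii) *If $\mu_{b,D}$ is spectral, then the program has a successful run.*

We have not tried to minimize $d$. Our method says nothing about the line or the plane.

## 3. Common spectra of random convolutions

We begin with the usual test for a spectrum.

**Lemma 3.1** ([JP]). *A countable set $\Lambda$ is a spectrum of $\mu$ if and only if $\sum_{\lambda\in\Lambda}|\widehat\mu(\eta+\lambda)|^2=1$ for all $\eta$. If the exponentials are orthogonal, it suffices to check this on an open set.*

Let $\omega=(T_j)_{j\ge1}$ be a sequence taken from a finite family of digit sets, and put $\mu_\omega=\delta_{b^{-1}T_1}*\delta_{b^{-2}T_2}*\cdots$. For $J\subset\mathbb N$, let $H_J=L^2(\prod_{j\in J}T_j)$ with the uniform product measure, and let
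$$e_{\xi,J}\big((t_j)\big)=\prod_{j\in J}e^{2\pi ib^{-j}\langle\xi,t_j\rangle}.$$
Then
$$\langle e_{\xi,J},e_{\xi',J}\rangle=\prod_{j\in J}m_{T_j}\big(b^{-j}(\xi-\xi')\big).$$
We write $H^\omega=H_{\mathbb N}$. A set $\Gamma$ is a *basis for* $H_J$ if the vectors $e_{\xi,J}$, $\xi\in\Gamma$, form an orthonormal basis.

The next lemma removes one tensor factor from a basis.

**Lemma 3.2.** *Let $\{g_\lambda\otimes h_\lambda\}$ be an orthonormal basis of $E\otimes H$, where $g_\lambda,h_\lambda$ are unit vectors and $\dim E<\infty$. Suppose the indices are divided into classes, and each class into $\dim E$ cells, such that:*

- *the vectors $h_\lambda$ from different classes are orthogonal;*
- *in each class $g_\lambda$ depends only on the cell, and the cells correspond to an orthonormal basis of $E$.*

*Let $H_\nu$ be the closed span of the $h_\lambda$ in the class $\nu$. Then $H=\bigoplus_\nu H_\nu$, and every cell of $\nu$ gives an orthonormal basis of $H_\nu$. In particular, keeping one cell in each class leaves an orthonormal basis of $H$.*

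**Proof.** Let $g_{\nu,i}$ be the vector of the $i$-th cell of $\nu$. The spaces $g_{\nu,i}\otimes H_\nu$ are mutually orthogonal, and each contains the basis vectors of its cell. By completeness, each is spanned by these vectors and together they fill $E\otimes H$. ∎

Put $s=d-1$ and write points of $\mathbb R^d$ as $(x,\xi)\in\mathbb R\times\mathbb R^s$. For a family $\mathcal T$ of digit sets, let $Z(\mathcal T)$ be the set of common zeros of their masks. Given a divisor $L$ of $b$, we call $(x,\xi)$ and $(x',\xi')$ *linked* if, for some $j\ge1$,
$$x-x'\in L^{-1}b^j(\mathbb Z\setminus L\mathbb Z),\qquad \xi-\xi'\in b^j\mathbb Z^s.\tag{3.1}$$

**Proposition 3.3.** *Let $\mathcal T$ be a finite family of simple subsets of $\mathbb Z^s$, all of cardinality $q$. Let $L$ divide $b$, with $L\ge(10d\,\#\mathcal T)^4$. One can compute a simple set $D\subset\mathbb Z^d$ with $\#D=Lq$ such that the following hold.*

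(i) *If the measures $\mu_\omega$, $\omega\in\mathcal T^{\mathbb N}$, have a common spectrum, then $\mu_{b,D}$ is spectral.*

(ii) *Distinct unlinked points $(x,\xi),(x',\xi')$ of a spectrum of $\mu_{b,D}$ satisfy*
$$\xi-\xi'\in\bigcup_{j\ge1}b^jZ(\mathcal T).\tag{3.2}$$

(iii) *If $\mu_{b,D}$ has a spectrum $\Lambda$, there are $\Gamma\subset\mathbb R^s$ and $\omega\in\mathcal T^{\mathbb N}$ with these properties. Distinct points of $\Gamma$ satisfy (3.2), and $\Gamma$ is a basis for $H^{\omega'}$ whenever $\omega'\in\mathcal T^{\mathbb N}$ differs from $\omega$ in finitely many places. We can require $\Gamma$ to contain the second components of a given unlinked pair in $\Lambda$.*

**Proof.** Let $\mathcal T^+$ consist of the sets in $\mathcal T$ and their translates by the $s$ unit coordinate vectors. Put $k=\#\mathcal T^+\le d\,\#\mathcal T$. We need a complete residue system $B$ modulo $L$, and sets $T_c\in\mathcal T^+$ for $c\in B$, with this property: for $0<\delta<L$ and $T,T'\in\mathcal T^+$, there are $c,c'\in B$ with $c-c'=\delta$, $T_c=T$ and $T_{c'}=T'$.

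For each $0\le a<L$, choose $a$ or $a+L$, and a member of $\mathcal T^+$, independently and uniformly. Given $\delta,T,T'$, there are at least $L/3$ disjoint pairs of residues with difference $\delta$, and each works with probability at least $1/(4k^2)$. The total probability of failure is at most $Lk^2e^{-L/(12k^2)}<1$. So a finite search finds $B$ and the $T_c$. Define
$$D=\bigcup_{c\in B}\{c\}\times T_c .$$

(i) The measure $\nu=\mu_{b,B}$ comes from a Hadamard triple, so it has a spectrum $\Lambda_0$. Almost every $z=\sum b^{-j}c_j$ determines $\omega(z)=(T_{c_j})$, and
$$\widehat\mu_{b,D}(x,\xi)=\int e^{2\pi ixz}\,\widehat\mu_{\omega(z)}(\xi)\,d\nu(z).$$
Parseval's identity gives
$$\sum_{\lambda\in\Lambda_0}|\widehat\mu_{b,D}(x+\lambda,\xi)|^2=\int|\widehat\mu_{\omega(z)}(\xi)|^2\,d\nu(z).$$
Each $\mu_{\omega(z)}$ is a translate of some $\mu_\omega$ with $\omega\in\mathcal T^{\mathbb N}$. By Lemma 3.1, the product of $\Lambda_0$ and the common spectrum is a spectrum of $\mu_{b,D}$.

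(ii) Let $\Lambda$ be a spectrum and fix $l$. Write the exponential of $\lambda$ on $D^{\mathbb N}$ as the product of its first $l$ factors and its tail $h_\lambda$. Let $W_\lambda$ be the projection onto $\mathbb Ch_\lambda$. Taking matrix entries in the first $l$ digits, Parseval's identity is equivalent to
$$\sum_{\lambda\in\Lambda}e^{2\pi i\langle\lambda,\sum_{j\le l}b^{-j}\delta_j\rangle}W_\lambda=\begin{cases}(\#D)^lI,&\delta_1=\dots=\delta_l=0,\\0,&\text{otherwise},\end{cases}\tag{3.3}$$
for all $\delta_1,\dots,\delta_l\in D-D$.

For $\sigma:\{0,\dots,L-1\}\to\mathcal T^+$ put $D_\sigma=\bigcup_a\{a\}\times\sigma(a)$. By construction $\#D_\sigma=\#D$ and $D_\sigma-D_\sigma\subset D-D$. So (3.3) shows that Parseval's identity survives when the first $l$ copies of $D$ are replaced by any $D_{\sigma_1},\dots,D_{\sigma_l}$. Unit vectors satisfying Parseval's identity form an orthonormal basis. Hence $\Lambda$ is still a basis after the replacement.

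Given two distinct points of $\Lambda$, take $l$ so large that their tails are not orthogonal. There must be one $j\le l$ such that all the masks $m_{D_\sigma}$ vanish at $(\theta_0,\theta)=b^{-j}(x-x',\xi-\xi')$. Changing one value of $\sigma$ shows that $m_T(\theta)$ is the same for all $T\in\mathcal T^+$. If it is zero, (3.2) holds. Otherwise, comparing $T$ with its translates gives $\theta\in\mathbb Z^s$. Then $\sum_{a<L}e^{2\pi ia\theta_0}=0$, which gives (3.1). In both cases $m_D(\theta_0,\theta)=0$.

(iii) At scale $j$, let the classes be the cosets of $L^{-1}b^j\mathbb Z\times b^j\mathbb Z^s$, and let the cells be the cosets of $b^j\mathbb Z^d$. Put $\rho=L^{-1}\sum_{c\in B}|m_{T_c}|^2$. By Plancherel's identity modulo $L$, the values of $|m_D(b^{-j}\lambda)|^2$ on the $L$ cells of a class add up to $\rho(b^{-j}\xi)$.

In each class meeting $\Lambda$, independently select one cell, with probability
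$$p_j(\lambda)=|m_D(b^{-j}\lambda)|^2/\rho(b^{-j}\xi).$$
Select arbitrarily if the denominator is zero. Let $\Lambda_l$ consist of the points selected at scales $1,\dots,l$. No two points of $\bigcap_l\Lambda_l$ are linked. By (ii), their second components are distinct and satisfy (3.2). They form the set $\Gamma$.

Fix $T_1,\dots,T_l\in\mathcal T$ and replace the first $l$ copies of $D$ by $\{0,\dots,L-1\}\times T_j$. Apply Lemma 3.2 successively to the $l$ factors $L^2(\{0,\dots,L-1\})$. Its hypothesis holds by the proof of (ii): two surviving points in different classes are orthogonal in some other factor that has not been removed. For $\phi\in H_{[1,l]}$, Parseval's identity now gives
$$\|\phi\|^2=\sum_{\lambda=(x,\xi)\in\Lambda_l}|\langle\phi,e_{\xi,[1,l]}\rangle|^2\prod_{j>l}p_j(\lambda)\rho(b^{-j}\xi).\tag{3.4}$$

Choose the later $T_j\in\mathcal T$ independently, each distributed up to translation as $T_c$ with $c$ uniform in $B$. Every member of $\mathcal T$ has positive probability. The right side of (3.4) is the expectation, over these choices and the later selections, of
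$$\sum_{\xi\in\Gamma}|\langle\phi\otimes1,e_{\xi,\mathbb N}\rangle|^2 .$$
By Bessel's inequality this sum is at most $\|\phi\|^2$, so equality holds almost surely. Letting $l$, $T_1,\dots,T_l$ and $\phi$ run through countably many choices, we see that almost surely $\Gamma$ is a basis for $H^\omega$. Null sets of sequences $\omega$ remain null under finite modifications, so the same holds for all $\omega'$.

Finally, the argument is unaffected if finitely many initial scales are selected deterministically. Given an unlinked pair, make the first $l_0$ selections so that both points survive. Since $p_j(\lambda)\ge|m_D(b^{-j}\lambda)|^2$, for large $l_0$ both survive forever with positive probability. ∎

## 4. Rigidity of sign vectors

Put $N=2^{11}$ and $n=N-3$. For $w\in\{10,12,\dots,36\}$, let $W=\{1,\dots,w\}$ and
$$G_w=\Big\{a\in\{\pm1\}^N:\prod_{i\in W}a_i=\prod_{i\notin W}a_i=1\Big\}\Big/\{\pm1\}.$$
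Under pointwise multiplication $G_w\cong\mathbb F_2^n$. Write $[a,a']=N^{-1}|\sum_ia_ia_i'|$, and call $a$ *balanced* if $[1,a]=0$. A *Hadamard subgroup* is a subgroup of order $N$ whose non-identity elements are balanced. Its cosets are called *contexts*.

The group $G_w$ is generated by the vectors with two minus signs, both in $W$ or both outside $W$. Each of these is the product of two balanced elements that differ by a transposition. So the balanced elements also generate $G_w$.

**Lemma 4.1.** (i) *Every balanced element of $G_w$ lies in a Hadamard subgroup.*

(ii) *Every character of $G_w$ which is not of the form $a\mapsto a_ia_j$ is trivial on some Hadamard subgroup.*

**Proof.** A bijection $\psi:\{1,\dots,N\}\to\mathbb F_2^{11}$ with $\sum_{i\in W}\psi(i)=0$ gives the Hadamard subgroup
$$K_\psi=\big\{((-1)^{\langle z,\psi(i)\rangle})_i:z\in\mathbb F_2^{11}\big\}.$$

(i) A random map $W\to\mathbb F_2^{10}$ with sum zero is injective with positive probability, since $\binom{36}2<2^{10}$. Extend such a map to $\psi'$, bijective on each of the two sets where the balanced vector $a$ is constant. Write $a_i=(-1)^{\epsilon_i}$ and take $\psi(i)=(\epsilon_i,\psi'(i))$.

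(ii) Write the character as $\prod_{i\in I}a_i$. Replacing $I$ by $I\triangle W^c$ if necessary, we may assume $\#(I\setminus W)\le N/2$. If $\#(I\setminus W)>6$, delete groups of four points from $I\setminus W$ until between three and six remain. Call the resulting set $I'$.

None of $W$, $I'$, $W\triangle I'$ has exactly two elements. Hence, for a random map $\psi:W\cup I'\to\mathbb F_2^{11}$ with sum zero on $W$ and on $I'$, each $\psi(i)+\psi(j)$ with $i\ne j$ is uniformly distributed. As $\binom{42}2<N$, some such map is injective.

Send the deleted groups, at most $N/8$ of them, onto unused cosets of a two-dimensional subspace. Each coset has sum zero. Any extension of $\psi$ to a bijection satisfies $\sum_{i\in I}\psi(i)=0$, so the character is trivial on $K_\psi$. ∎

**Proposition 4.2.** *Let $P_a$, $a\in G_w$, be orthogonal projections in a Hilbert space. Suppose that $\sum_{a\in Q}P_a$ is the same projection for all contexts $Q$. Then*
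$$\|P_{a'}h\|=[a,a']\,\|h\|\qquad(h\in\operatorname{ran}P_a).\tag{4.1}$$
*In particular, if one $P_a$ is non-zero, then all are.*

**Proof.** By translation we may take $a=1$. Put $F(z)=P_zh$. The Fourier coefficient of $F$ vanishes at every non-trivial character which is trivial on a Hadamard subgroup. By Lemma 4.1(ii),
$$F(z)=c_0+\sum_{i<j}z_iz_jc_{ij},$$
with vector coefficients $c_{ij}=c_{ji}$. This formula extends $F$ to $\{\pm1\}^N$. The projections in a context are mutually orthogonal, because their sum is a projection. So Lemma 4.1(i) shows that $F$ vanishes at the balanced elements of $G_w$.

In fact $F$ vanishes at every balanced $z\in\{\pm1\}^N$. Choose five disjoint pairs $(i,j)\in W\times W^c$ with $z_i\ne z_j$. Flipping subsets of these pairs gives a cube $\{\pm1\}^5$ of balanced vectors. On this cube $F$ has degree at most two and vanishes on one parity class, so $F=\pm\epsilon_1\cdots\epsilon_5F$. The right side contains only monomials of degree at least three. Therefore $F=0$ on the cube.

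For distinct $i,j,k,l$, consider balanced vectors with $z_i=-z_j$ and $z_k=-z_l$, and flip the two pairs. This gives $c_{ik}-c_{il}-c_{jk}+c_{jl}=0$. Thus $\ell_i=\frac12(c_{ij}+c_{ik}-c_{jk})$ does not depend on $j,k$, and $c_{ij}=\ell_i+\ell_j$. It follows that
$$F(z)=\Big(\sum_iz_i\Big)\Big(\sum_iz_i\ell_i\Big),$$
since the two sides differ by a constant and agree at balanced vectors.

On $G_w$ we have $\|F(z)\|^2=\langle F(z),h\rangle$. The even monomials of degree at most four are distinct characters of $G_w$, because $w,N-w>8$. So the terms of degree four on the left vanish. With $r_{ij}=\operatorname{Re}\langle\ell_i,\ell_j\rangle$, this says that $\sum_{\{i,j\}\subset I}r_{ij}=0$ whenever $\#I=4$. By averaging, the same holds whenever $\#I\ge4$. Inclusion and exclusion over $I$, $I\cup\{i\}$, $I\cup\{j\}$, $I\cup\{i,j\}$ gives $r_{ij}=0$.

Hence $\|\sum z_i\ell_i\|$ is constant, and its value at $z=1$ is $\|h\|/N$. This proves (4.1). The last assertion follows because $G_w$ is generated by elements $a$ with $[1,a]=1-4/N$. ∎

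Let $K_0$ be the group of characters of $\mathbb F_2^{11}$, viewed as sign vectors of length $N$. A *letter* is an element $c=(c_1,c_2,c_3)$ of
$$\mathcal A=G_{w_1}\times G_{w_2}\times K_0 .$$
Two letters are *adjacent* if they differ in exactly one component, and there by a balanced vector. A *clique* is a set of $N$ pairwise adjacent letters. If any two letters of a set differ in exactly one component, that component is the same for all pairs. We call it the *direction* of the set.

For a triple $\pi$ of permutations of $\{1,\dots,N\}$, put
$$c^\pi_i=c_{1,\pi_1(i)}\,c_{2,\pi_2(i)}\,c_{3,\pi_3(i)}.$$
Then $c^\pi$ is a unit vector of $E=L^2(\{1,\dots,N\})$, defined up to sign. Every clique gives an orthonormal basis of $E$.

**Lemma 4.3.** *If $c$ and $c'$ differ in at least two components, then $|\langle c^\pi,c'^\pi\rangle|$ is not constant in $\pi$.*

**Proof.** Assume $c'=1$, and let $c_e$ be a non-constant component. We can permute the other two components so that their product $z$ is non-constant. Then permute $c_e$ so that there are two positions at which both $c_e$ and $z$ take different values. Exchanging these two entries of $c_e$ changes $\sum_ic_i^\pi$ by $\pm4$. Both sums are multiples of $4$, since every component has an even number of minus signs. So their absolute values differ. ∎

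**Lemma 4.4.** *Let $Y$ and $X_a$, $a\in G_w$, be disjoint sets. Suppose each of their points $\xi$ has a letter $c(\xi)\in\mathcal A$ and a vector $h_\xi$ in a Hilbert space $H\ne0$. Assume that for every context $Q$:*

- *the letters occurring in $S_Q=Y\cup\bigcup_{a\in Q}X_a$ form a clique $C_Q$;*
- *for each $c\in C_Q$, the vectors $h_\xi$ with $\xi\in S_Q$ and $c(\xi)=c$ form an orthonormal basis of $H$.*

*If $C_Q$ depends on $Q$, then $Y=\emptyset$ and each $X_a$ carries a single letter $\varphi(a)$. The map $\varphi$ is injective, and its image has a direction $e\in\{1,2\}$ with $w_e=w$.*

**Proof.** Fix $\pi$ and take $c\in C_Q\setminus C_{Q'}$. We first show that $c$ occurs in only one of the sets $X_a$, $a\in Q$. It does not occur in $Y$, since $Y\subset S_{Q'}$. Choose $c'\in C_{Q'}$ with $\langle c^\pi,c'^\pi\rangle\ne0$. Then $c'\notin C_Q$, so $c'=c(\xi')$ for a point $\xi'$ of some $X_{a'}$.

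Let $U$ be any unitary operator on $H$. To each $\xi$ attach the vector $c(\xi)^\pi\otimes h_\xi$, with $h_\xi$ replaced by $Uh_\xi$ when $c(\xi)=c$. Every context gives an orthonormal basis of $E\otimes H$. So Proposition 4.2 applies to the projections onto the closed spans of the $X_a$. For $a\in Q$ it yields
$$[a,a']^2=C+|\langle c^\pi,c'^\pi\rangle|^2\,\|R_aU^*h_{\xi'}\|^2 .$$
Here $C$ does not depend on $U$, and $R_a$ is the projection onto the closed span of the $h_\xi$ with $\xi\in X_a$ and $c(\xi)=c$. As $U$ is arbitrary, $R_a$ is $0$ or $I$. Since $\sum_{a\in Q}R_a=I$, the claim follows.

Put $C_0=\bigcap_QC_Q$. Let $P_a$ be the projection of $E$ onto the span of the $c^\pi$, where $c\notin C_0$ occurs in $X_a$. By the claim, $\sum_{a\in Q}P_a$ is the projection onto the orthogonal complement of $\{c^\pi:c\in C_0\}$, which is non-zero. By Proposition 4.2 every $P_a$ is non-zero. A context has $N=\dim E$ elements, so every $P_a$ has rank one and $C_0=\emptyset$. Thus $Y=\emptyset$ and $\varphi$ is defined.

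Now (4.1) gives $|\langle\varphi(a)^\pi,\varphi(a')^\pi\rangle|=[a,a']$ for every $\pi$. Hence $\varphi$ is injective, and by Lemma 4.3 its image has a direction $e$. We have $e\ne3$ because $\#G_w>N$. So $\varphi$ induces a bijection $G_w\to G_{w_e}$ preserving $[\cdot,\cdot]$. The number of $a'$ with $[a,a']=1-4/N$ is $\binom w2+\binom{N-w}2$, and this number determines $w$. ∎

## 5. Spectra from runs

Fix a program. Give its counters distinct numbers $w(u)\in\{10,12,\dots,36\}$, and identify $G_u=G_{w(u)}$ with $\mathbb Z^n/2\mathbb Z^n$. In $\mathbb R^s$ reserve disjoint *blocks* of $n$ coordinates: two blocks $y=(y_1,y_2)$, and one block $x_u$ for each counter. This is possible because $16n\le s$.

Let $\beta\ge2^{32}$ be a power of two. In Sections 5 and 6 the notation of Section 3 refers to the base $\beta$, so level $j$ has scale $\beta^{-j}$. We now attach a family $\mathcal T_j$ to each level. We say that $\xi,\xi'$ are *separated at level $j$* if $\beta^{-j}(\xi-\xi')\in Z(\mathcal T_j)$.

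**Debit levels.** A level $j$ with instruction $\operatorname{debit}(u)$ uses only the block $x_u$. The family $\mathcal T_j$ consists of all sets
$$T=\{0,t_1\}+\dots+\{0,t_{n-11}\},\qquad t_i\in\{0,1,2,3\}^n,\tag{5.1}$$
where the $t_i$ reduce modulo $2$ to a basis of the annihilator of a Hadamard subgroup $K\subset G_u$.

Let $\theta$ be a common zero, and fix such a basis modulo $2$. For some $i$, every lift $t_i$ satisfies $\langle t_i,\theta\rangle\in\frac12+\mathbb Z$. So the $x_u$-block of $\theta$ lies in $\frac12\mathbb Z^n$. Also $m_T(a/2)=1_K(a)$. By Lemma 4.1(i) we obtain:

**(D)** $\xi,\xi'$ are separated at $j$ if and only if $x_u-x_u'=\frac12\beta^ja$, where $a\in\mathbb Z^n$ and the image of $a$ in $G_u$ is neither $1$ nor balanced.

**Credit levels.** A level $j$ with instruction $\operatorname{credit}(u;v_1,v_2)$ uses the blocks $y_1,y_2,x_u$. Map $\mathbb Z^{3n}$ onto $\mathcal A=G_{v_1}\times G_{v_2}\times K_0$ by reducing modulo $2$ and keeping only the first $11$ coordinates of the third block.

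For each $\pi$, the maps $c\mapsto c_1^\pi c_i^\pi$, $1\le i\le N$, are distinct characters of $\mathcal A$. On $\mathbb Z^{3n}$ they have the form $z\mapsto(-1)^{\langle t_i,z\rangle}$. The family $\mathcal T_j$ consists of all sets $\{t_1,\dots,t_N\}\subset\{0,1,2,3\}^{3n}$ obtained in this way.

Changing one entry of one digit by $2$ shows that a common zero is half-integral in these blocks. If $z$ has image $c$, then $|m_T(z/2)|=|\langle c^\pi,1\rangle|$. By Lemma 4.3 we obtain:

**(C)** $\xi,\xi'$ are separated at $j$ if and only if $(y,x_u)-(y',x_u')=\frac12\beta^jz$, where $z\in\mathbb Z^{3n}$ and the image of $z$ in $\mathcal A$ is adjacent to $1$.

In all these sets the digits are distinct modulo $2$ and have $\ell^1$-norm at most $3n^2$.

**Proposition 5.1.** *If the program has a successful, full and slow run, then the measures $\mu_\omega$, $\omega\in\prod_j\mathcal T_j$, have a common spectrum.*

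**Proof.** Call a credit level *active* if the run makes a credit there, and *passive* otherwise. Pair the $i$-th credit received by a counter with its $i$-th debit. This pairs all active levels with all debit levels. We group the levels into *events*, and give each event a set of frequency digits.

- An active level $j$ with chosen target $v_e$, and its partner $k$, form the event $\{j,k\}$. Its digits have $\frac12\beta^ja$ in the block $y_e$ and $\frac12\beta^ka$ in the block $x_{v_e}$, for $a\in\{0,1\}^n$.
- A passive level $j$ testing $u$ forms the event $\{j\}$. Its digits have $\frac12\beta^ja$ in the block $x_u$, for $a\in\{0,1\}^{11}\times\{0\}^{n-11}$.

Order the events of the first kind by their active levels. If $j$ is passive and tests $u$, then $u$ is negative there. So the last debit of $u$ below $j$ is paired with an active level above $j$. Insert $\{j\}$ after that event and before the next event of the first kind. Passive levels inserted in the same place are listed in increasing order. This order has the following property.

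**(O)** If $i<j$ and level $i$ carries frequency digits in a block used by level $j$, then the event of $i$ strictly precedes that of $j$.

For the blocks $y_1,y_2$ this is immediate. For $x_u$, the debits of $u$ and the passive levels testing $u$ are listed in increasing order. It remains to consider an active level $j$ testing $u$. In that case all earlier debits of $u$ have partners below $j$, which gives (O).

Let $\Gamma$ be the set of sums with one digit from each event, all but finitely many being zero. Contributions from levels above $j$ become integers after division by $\beta^j$. By (O), the factor $e_{\xi,\{j\}}$ therefore depends only on the event of $j$ and the earlier events.

Suppose two digit sequences first differ at an event $\{j,k\}$, by $a\ne1$ in $G_{v_e}$. They are separated at $j$ if $a$ is balanced, and at $k$ if it is not. If they first differ at a passive event $\{j\}$, they are separated at $j$. So $\Gamma$ is an orthogonal set. The number of digits of an event $J$ equals $\dim H_J$, since $2^n=N\cdot2^{n-11}$. Thus, when the earlier digits are fixed, the digits of $J$ give an orthonormal basis of $H_J$.

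To prove completeness, fix $\omega$ and $\eta\in[-1,1]^s$. Choose the digits of the successive events at random. The conditional probability of a digit of $J$ is
$$\prod_{j\in J}|m_{T_j}(\beta^{-j}(\eta+\xi))|^2,$$
where $\xi$ is the sum of that digit and the earlier ones. These numbers add up to one by the preceding paragraph. The sum $\sum_{\xi\in\Gamma}|\widehat\mu_\omega(\eta+\xi)|^2$ is the probability of the set $\Omega$ of sequences that are eventually zero. We must show that $\mathbb P(\Omega)=1$.

Let $J(t)$ be the union of the events preceding the event of the first active level above $t$. Given their digits, with sum $\xi$, the probability that all later digits vanish is
$$R_t(\xi)=\prod_{j\notin J(t)}|m_{T_j}(\beta^{-j}(\eta+\xi))|^2 .$$
For $j\notin J(t)$, let $i<j$ be the highest level at which $\xi$ has a non-zero digit in a block used by $j$, with $i=0$ if there is none. In these blocks the coordinates of $\beta^{-j}(\eta+\xi)$ are within $2\beta^{i-j}$ of integers. Hence
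$$|m_{T_j}(\beta^{-j}(\eta+\xi))|^2\ge1-24\pi n^2\beta^{i-j}\ge1-4^{i-j}.\tag{5.2}$$

The debits of $f$ outside $J(t)$ all have the same $i$, so together they contribute at least $\frac23$. Call the other levels *ordinary*. They do not use $x_f$, because $f$ is never tested.

Suppose that at time $t$ all counters other than $f$ lie in $[-M,M]$, and put $\Delta=Mp$. A debited counter is debited in every period. So the ordinary levels in $J(t)$ are at most $t+\Delta$, and those outside $J(t)$ exceed $t-\Delta$. By (5.2),
$$R_t(\xi)\ge\tfrac23\cdot\tfrac23\cdot(\tfrac34)^{2\Delta}\ge\tfrac49\,2^{-\Delta}.\tag{5.3}$$
Suppose the same bound on the counters holds at time $t'=t+2\Delta$, and all digits in $J(t')\setminus J(t)$ vanish. Then every ordinary level outside $J(t')$ lies above the ordinary levels carrying non-zero digits of $\xi$. In that case $R_{t'}(\xi)\ge\frac49$.

Take $t$ and $M$ as in the definition of a slow run. The interval $[t,t+12^\Delta]$ contains $3\cdot2^\Delta$ consecutive intervals of length $2\Delta$. By (5.3), whatever the digits in $J(t)$, with probability at least $\frac12$ one of these intervals has only zero digits. Stopping at the end of the first such interval, we get
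$$\mathbb P\big(\Omega\mid\text{digits in }J(t)\big)\ge\tfrac29 .$$
This holds for infinitely many $t$, so $\mathbb P(\Omega)=1$ by Lévy's zero–one law. Lemma 3.1 completes the proof. ∎

## 6. Runs from spectra

In this section $\Gamma$ is a basis for $H^\omega$, where $\omega\in\prod_j\mathcal T_j$, and any two points of $\Gamma$ are separated at some level. A debit level $k$ is *free* if $\Gamma$ remains a basis whenever $T_k$ is replaced by another member of $\mathcal T_k$. Let $\mathcal C$ be the set of credit levels.

**Proposition 6.1.** (i) *If every debit level is free, the program has a successful run.*

(ii) *Suppose only one counter is debited. Let $\gamma,\gamma'\in\Gamma$ be separated at a free debit level and at no credit level. Then, for some $j\in\mathcal C$,*
$$y(\gamma)-y(\gamma')\in\tfrac12\beta^j(\mathbb Z^{2n}\setminus2\mathbb Z^{2n}).$$

We first remove the debit levels. If level $j$ debits or tests $u$, the *class* of a point at that level is the residue of $x_u$ modulo $\frac12\beta^j\mathbb Z^n$. At a debit level, a base point in a class identifies its residues modulo $\beta^j\mathbb Z^n$ with $G_u$. We call this element of $G_u$ the *digit* of the point. The *cells* of the class are the cosets of the Hadamard subgroup belonging to $T_j$. They correspond to an orthonormal basis of $H_{\{j\}}$.

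Suppose one cell is selected in every class at every debit level. Let $\Gamma_*$ consist of the points selected at all debit levels, and let $\Gamma_k$ consist of those selected at all debit levels other than $k$.

**Lemma 6.2.** *The cells can be selected so that $\Gamma_k$ is a basis for $H_{\{k\}\cup\mathcal C}$, for every free $k$ and every $T_k\in\mathcal T_k$. In the situation of Proposition 6.1(ii), with $k$ the separating level, we can also arrange that $\gamma\in\Gamma_*$ and $\gamma'\in\Gamma_k$.*

**Proof.** Select independently, giving the cell of $\xi$ at level $j$ the probability $|m_{T_j}(\beta^{-j}\xi)|^2$. By (D), two points selected at $j$ are not separated there. So $\Gamma_k$ is an orthogonal set in $H_{\{k\}\cup\mathcal C}$.

Let $\phi$ in this space depend only on levels up to $l\ge k$. Remove the debit levels up to $l$, other than $k$, by Lemma 3.2, and apply Parseval's identity to $\phi\otimes1$. The factors from the later debit levels are exactly the selection probabilities. As in (3.4), the expectation of
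$$\sum_{\xi\in\Gamma_k}|\langle\phi,e_{\xi,\{k\}\cup\mathcal C}\rangle|^2$$
is therefore $\|\phi\|^2$. Bessel's inequality gives equality almost surely. Countably many choices of $k,T_k,\phi$ suffice.

For the last assertion, $\gamma$ and $\gamma'$ have the same digit at the debit levels below $k$, and different classes at those above $k$. So we can make a long initial segment of the selections deterministically, as required. Both points then survive all later selections with positive probability. ∎

Next we look at one credit level. For $j\in\mathcal C$, put $\mathcal C_j=\mathcal C\cap[j,\infty)$ and let $j^+$ be the next credit level. A set $S$ is *$j$-complete* if it is a basis for $H_{\mathcal C_j}$ and any two of its points are separated at a level in $\mathcal C_j$.

By (C), $y$ is constant modulo $\frac12\beta^j\mathbb Z^{2n}$ on such a set. Choose an origin for $y$ in this residue, and a base point for $x_u$ in each class. Every point then has a letter in $\mathcal A$. Two points are separated at $j$ exactly when they have the same class and adjacent letters.

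**Lemma 6.3.** *The letters of a $j$-complete set $S$ form a clique, and the points with any one of these letters form a $j^+$-complete set. If the clique has direction $1$ or $2$, then $S$ lies in a single class.*

**Proof.** Suppose $(c_1,c_2)$ is not constant on $S$. Points with different $(c_1,c_2)$ differ in $y$ modulo $\beta^j$, so they cannot be separated at a later credit level. They therefore have the same class, the same $c_3$, and adjacent letters. It follows that the class and $c_3$ are constant on $S$, and that the letters are pairwise adjacent. The vector $e_{\xi,\{j\}}$ depends only on the letter, and different letters give orthogonal vectors. By completeness there are $N$ letters, and each carries a basis for $H_{\mathcal C_{j^+}}$.

If $(c_1,c_2)$ is constant, apply Lemma 3.2 with the cells given by $c_3$. Each of the $N$ values of $c_3$ carries a basis for $H_{\mathcal C_{j^+}}$.

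In both cases, points with the same letter are not separated at $j$, so they are separated at a later credit level. ∎

**Proof of Proposition 6.1.** Select cells by Lemma 6.2. By Lemma 3.2 at a free level, $\Gamma_*$ is non-empty. Fix $\gamma\in\Gamma_*$, which in part (ii) is the given point.

Let $k$ be a free level debiting $v$. For $a\in G_v$, let $X_a$ consist of the points of $\Gamma_k$ in the class of $\gamma$ at level $k$ whose digit, measured from $\gamma$, is $a$. Let $Y$ consist of the points of $\Gamma_*$ in the other classes. For a context $Q\subset G_v$, put
$$S_Q=Y\cup\bigcup_{a\in Q}X_a .$$
Apply Lemma 3.2 to $\Gamma_k$, with $T_k$ belonging to the subgroup of $Q$. The spaces $H_\nu$ do not depend on $T_k$, so every $S_Q$ is a basis for $H_{\mathcal C}$. No two of its points are separated at a debit level. One of the sets $S_Q$ is $\Gamma_*$.

*Paying a debit.* We go through the credit levels in increasing order, treating all free $k$ at once. Letters are measured with $y(\gamma)$ as origin and with $\gamma$ as the base point of its own class. The other base points will be chosen below, and they are the same for all $k$. For $S\subset\Gamma$, let $S^j$ consist of the points of $S$ whose letters at all credit levels below $j$ are defined and equal to $1$.

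At the first credit level $j$, every $S_Q^j$ is $j$-complete. Suppose this holds at some $j\in\mathcal C$. Proposition 4.2 applies to the projections onto the closed spans of the $X_a^j$ in $H_{\mathcal C_j}$. Since $\gamma\in X_1^j$, it gives
$$\sum_{\xi\in X_a^j}|\langle e_{\gamma,\mathcal C_j},e_{\xi,\mathcal C_j}\rangle|^2=[1,a]^2,\tag{6.1}$$
and it shows that every $X_a^j$ is non-empty. Balanced elements generate $G_v$, so Lemma 4.1(i) has the following consequence.

**(∗)** A function which is constant on each $S_Q^j$ is constant on their union.

In particular, letters at level $j$ are defined on this union. By Lemma 6.3 the letters of $S_Q^j$ form a clique $C_Q$. If all the cliques coincide, they contain the letter $1$ of $\gamma$. Then every $S_Q^{j^+}$ is $j^+$-complete, and we continue.

Otherwise we stop, say that $k$ is *paid* at $j$, and put $\tau(k)=j$. Lemma 4.4 then gives:

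**(P)** All the sets $S_Q^j$ lie in the class of $\gamma$ at level $k$. On their union, the letter at level $j$ is an injective function of the digit at level $k$. The letters have a direction $e\in\{1,2\}$, and the target $v_e$ of level $j$ is $v$.

*Forcing payment.* Suppose $k$ is unpaid when we reach $j_0$. Let $\gamma'\in X_a^{j_0}$, with $a\ne1$, be separated from $\gamma$ at no level in $\mathcal C_{j_0}$. Until $k$ is paid, take $\gamma'$ as the base point of its class whenever this class differs from that of $\gamma$. We claim that $k$ is then paid at some $j$, and that $\gamma'\in X_a^j$.

Indeed, suppose $\gamma'\in X_a^j$ and the cliques at $j$ coincide. Then the letters of $\gamma$ and $\gamma'$ are equal or adjacent. If they are adjacent in direction $3$, the two points have the same class, by our choice of base points. If they are adjacent in direction $1$ or $2$, they have the same class by Lemma 6.3 and (∗). In either case they would be separated at $j$. So the letters are equal, and $\gamma'\in X_a^{j^+}$.

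If this went on forever, (6.1) would give
$$|\langle e_{\gamma,\mathcal C_j},e_{\gamma',\mathcal C_j}\rangle|\le[1,a]<1$$
for all $j$. But the left side tends to $1$. This proves the claim.

Part (ii) follows by using the given $\gamma'$ from the first credit level. By (P), its letter at $\tau(k)$ differs from that of $\gamma$ in direction $1$ or $2$.

For part (i), let $k$ be the least level still unpaid when we reach $j_0$, and take $a$ with $0<[1,a]<1$. By (6.1), some $\gamma'\in X_a^{j_0}$ is not orthogonal to $\gamma$ in $H_{\mathcal C_{j_0}}$. It is therefore not separated from $\gamma$ at any level in $\mathcal C_{j_0}$. Use it until $k$ is paid, and then pass to the next unpaid level. In this way every debit is paid.

*The run.* The map $\tau$ is injective. Indeed, if $\tau(k)=j$, the direction of the letters of $\Gamma_*^j$ determines $v$. By (P), $k$ is then the unique level such that $x_v$ is constant on $\Gamma_*^j$ modulo $\frac12\beta^k$ but not modulo $\beta^k$.

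Now let $j=\tau(k)$ test $u$, and let $k'<j$ debit $u$. By Lemma 6.3, $x_u$ is constant modulo $\frac12\beta^j$ on $\Gamma_*^j$. So the digit at level $k'$ is constant on $\Gamma_*^i$ for all $i\ge j$. By (P) it is not constant when $i=\tau(k')$. Hence $\tau(k')<j$.

At each level $\tau(k)$, credit the counter debited at $k$, and decline all other credits. We have just shown that the tested counter is non-negative whenever a credit is made. So this is a run, and it is successful. ∎

**Proof of Theorem 2.5.** Put $b=\beta^p$ and
$$\mathcal T=\Big\{\sum_{j=1}^p\beta^{p-j}T_j:\ T_j\in\mathcal T_j\Big\}.\tag{6.2}$$
These sets are simple for $b$ and have the same cardinality. Their number is bounded independently of $\beta$. So we can take $\beta$ large enough for Proposition 3.3 to apply with $L=b$.

The mask of a set in (6.2) is a product of $p$ masks, which can be chosen independently. Hence (3.2) says exactly that $\xi,\xi'$ are separated at some level. Part (i) now follows from Propositions 5.1 and 3.3(i). Part (ii) follows from Propositions 3.3(iii) and 6.1(i). ∎

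## 7. Sparse spectra and complexity

For the first theorem we use a program in which the credits fall far behind the debits.

**Proof of Theorem 2.1.** Take two counters $o$ and $f$. The program consists of $\operatorname{credit}(o;f,f)$ followed by $r$ copies of $\operatorname{debit}(f)$. The counter $o$ stays zero, so any full run is successful and slow. Put $\beta=2^{32}$ and $b=\beta^{r+1}$.

Fix a set $T^0$ of the form (5.1). Let $\mathcal T'$ be the subfamily of (6.2) in which at most $n$ of the $r$ debit sets differ from $T^0$. Then $\#\mathcal T'=O(r^n)$ as $r\to\infty$.

We claim that $Z(\mathcal T')=Z(\mathcal T)$. For fixed $\xi$ and $i$, the relation $\beta^{-j}\langle t_i,\xi\rangle\in\frac12+\mathbb Z$ holds for at most one $j$. So $m_{T^0}(\beta^{-j}\xi)$ vanishes for at most $n$ values of $j$. If no level of a period gives a common zero, we can therefore make all its masks non-zero by replacing $T^0$ at no more than $n$ levels. This proves the claim.

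Let $L$ be the least power of two with $L\ge(10d\,\#\mathcal T')^4$. Then $L=O(r^{4n})$, and $L$ divides $b$ for large $r$. Let $D$ be given by Proposition 3.3 for $\mathcal T'$. By Propositions 5.1 and 3.3(i), $\mu_{b,D}$ is spectral. For large $r$,
$$\dim_H\mu_{b,D}\ge\frac{(n-11)r}{32(r+1)}>60 .$$

Let $\Lambda$ be any spectrum, and let $(x,\xi),(x',\xi')$ be distinct unlinked points of $\Lambda$. We show that one of the $3n$ coordinates of $\xi-\xi'$ in the blocks $y_1,y_2,x_o$ lies in
$$\beta^j\big(\tfrac12+\mathbb Z\big)\quad\text{for some }j\in\mathcal C.\tag{7.1}$$
If $\xi,\xi'$ are separated at a credit level, this follows from (C). Otherwise, by Proposition 3.3(ii), they are separated at a debit level $k$. Take $\Gamma\ni\xi,\xi'$ and $\omega$ from Proposition 3.3(iii). After a finite modification, $\omega$ uses $T^0$ at all debit levels of the period containing $k$. Then $k$ is free, and Proposition 6.1(ii) gives (7.1).

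Now consider the points of $\Lambda$ in a half-open cube of side $b^t$. For two such points, (3.1) can hold only with $j\le t$, and (7.1) only at one of the first $t$ credit levels. To each point attach the following residues:

- $\lfloor Lb^{-j}x\rfloor$ modulo $L$, for $j\le t$;
- $\lfloor2\beta^{-j}\xi_i\rfloor$ modulo $2$, for the first $t$ credit levels $j$ and the $3n$ coordinates $i$ above.

Distinct points receive different lists. So the cube contains at most $(2^{3n}L)^t$ points of $\Lambda$, and
$$\dim^+\Lambda\le\frac{\log(2^{3n}L)}{\log b}=O\Big(\frac{\log r}{r}\Big).$$
This bound does not depend on $\Lambda$, and it is less than $\varepsilon$ for large $r$. ∎

For the second theorem we need a standard complete problem. A nondeterministic two-counter machine has finitely many states and transitions, and two non-negative counters which start at zero. Whether a transition is enabled depends on the state and on which counters vanish. A transition changes the state, and changes each counter by a fixed amount. Mark the transitions that enter the initial state. The existence of an infinite computation using marked transitions infinitely often is a $\Sigma^1_1$-hard problem [HPS], [AH]. We call such a computation *recurrent*.

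**Proof of Theorem 2.2.** By Lemma 3.1, $\mu_{b,D}$ is spectral if and only if there is a finite or infinite sequence $(\lambda_i)$ such that the exponentials are orthogonal and
$$\sum_i|\widehat\mu_{b,D}(\eta+\lambda_i)|^2=1\qquad\text{for all }\eta\in\mathbb Q^d .$$
Rational $\eta$ suffice because the sum is continuous for an orthogonal family. Since $\widehat\mu_{b,D}$ is computable from $(b,D)$, this is an arithmetical condition on the sequence. So spectrality is $\Sigma^1_1$.

For hardness, take a machine and add an unmarked idle transition at each state. We shall construct a program with two properties:

- a successful run yields a recurrent computation;
- a recurrent computation yields a successful, full and slow run.

By Theorem 2.5, the associated measure is then spectral if and only if the machine has a recurrent computation.

Only full runs need to be considered. Given any run, follow its choices of target and also accept every other permitted credit. By induction no counter is ever smaller than in the given run, so all of its credits remain permitted. Thus a successful run yields a successful full run.

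We use six integer variables $\mathsf X,\mathsf Y,\mathsf S,\mathsf B,\mathsf T,\mathsf A$. A variable $\mathsf V$ is stored in two counters, $\mathsf V^+=\mathsf V$ and $\mathsf V^-=-\mathsf V$. Together with $f$ and a counter $o$ which stays zero, this makes $14$ counters.

In a full run, $\operatorname{credit}(o;v,v)$ always adds $1$ to $v$, so we can add any constant to a counter. For $u\ne v$ we can perform "if $u\ge t$, add $1$ to $v$": add $-t$ to $u$, execute $\operatorname{credit}(u;v,v)$, and add $t$ to $u$. This gives the following operations.

1. Add a constant to $\mathsf V$.
2. Add $1_{\mathsf U\ge t}$ to a different variable $\mathsf V$. To do so, add $1$ to $\mathsf V^+$ if $\mathsf U^+\ge t$, debit $\mathsf V^-$, and add $1$ to $\mathsf V^-$ if $\mathsf U^-\ge1-t$. Exchanging $\mathsf V^+$ and $\mathsf V^-$ gives subtraction. Hence we can add $F(\mathsf U)$, for any $F:\mathbb Z\to\mathbb Z$ which is constant near $+\infty$ and constant near $-\infty$.
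3. Add a freely chosen bit to $\mathsf B$, by $\operatorname{debit}(\mathsf B^-)$ followed by $\operatorname{credit}(o;\mathsf B^+,\mathsf B^-)$.

The variables $\mathsf X,\mathsf Y$ hold the counters of the machine, and $\mathsf S$ holds its state. Number the states consecutively from the initial state $0$, and number the transitions $0,\dots,q-1$. Let $\bar{\mathsf S}$ and $\bar{\mathsf B}$ be $\mathsf S$ and $\mathsf B$ truncated to these ranges. One period of the program is as follows.

(a) Add $q-1$ free bits to $\mathsf B$.

(b) Add $\bar{\mathsf B}+q(1_{\mathsf X\ge1}+2\cdot1_{\mathsf Y\ge1}+4\bar{\mathsf S})$ to $\mathsf T$. The value of $\mathsf T$ now determines whether transition $\bar{\mathsf B}$ is enabled. If it is not, subtract $1$ from $\mathsf A$. Then subtract the same expression from $\mathsf T$.

(c) Add to $\mathsf S,\mathsf X,\mathsf Y$ the changes prescribed by transition $\bar{\mathsf B}$.

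(d) Add $1$ to $\mathsf A$ if $\bar{\mathsf B}$ is marked. Credit $f$ if $\mathsf A^+\ge1$. Then undo the addition to $\mathsf A$.

(e) Add $q-1$ free bits to $\mathsf B$, and subtract $q-1$. If $\mathsf B\ne0$, subtract $1$ from $\mathsf A$.

(f) Debit $f$. Add $1$ to each variable and subtract it again.

By (f), a full run is successful exactly when $f$ is credited infinitely often. The value of $\mathsf A$ at the end of a period never increases, and after a subtraction in (b) or (e) the counter $f$ is never credited again. In a successful full run there is therefore no such subtraction. Each period performs an enabled transition, and infinitely many of these are marked. This is a recurrent computation.

Conversely, a recurrent computation tells us how to choose the bits in (a) and (e), and this gives a successful full run. Before each transition we may insert any number of idle periods. During these periods the counters other than $f$ have a bound $M$ which does not depend on how many periods are inserted. Inserting more than $12^{Mp}$ of them each time makes the run slow. ∎

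**Proof of Corollary 2.3.** A $\Sigma^1_1$-complete set is not $\Pi^1_1$, and in particular it is not arithmetical. By Kleene's theorem (see [Sa]), the existence of a hyperarithmetical sequence satisfying an arithmetical condition is a $\Pi^1_1$ property. So the pairs $(b,D)$ with a hyperarithmetical spectrum form a $\Pi^1_1$ subset of the spectral pairs, and this subset must be proper. ∎
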